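\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,times}

\theoremstyle{definition}
\newtheorem{defn}{\indent\bf Definition}
\newtheorem{rem}[defn]{\indent\bf Remark}
\theoremstyle{plain}
\newtheorem{lemma}[defn]{\indent\bf Lemma}
\newtheorem{prop}[defn]{\indent\bf Proposition}
\newtheorem{thm}[defn]{\indent\bf Theorem}
\newtheorem{cor}[defn]{\indent\bf Corollary}

\def\GL{\mathop{\rm GL}\nolimits}
\def\PGL{\mathop{\rm PGL}\nolimits}
\def\Ad{\mathop{\rm Ad}\nolimits}
\def\Sym{\mathop{\rm Sym}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\A{\mathbb A}
\def\cX{{\mathcal X}}\def\cP{{\mathcal P}}\def\cO{{\mathcal O}}\def\cQ{{\mathcal Q}}

\begin{document}

\title[Quintic fields and the Ramanujan--Petersson problem]{Hecke operators, Dedekind's conjecture for quintic fields, and the Ramanujan--Petersson problem for $\GL(5)$}
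\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an extension $K/F$ of degree five, where $F$ is a totally real number field. We prove that $\zeta_K(s)/\zeta_F(s)$ is entire, and we prove the corresponding statement for twists by Hecke characters. This settles Dedekind's conjecture for all quintic fields.

The result is known when $K$ has exactly one real place above each real place of $F$. We carry it to the other signatures by means of the Hecke operators of $\GL(5)$ and a unique continuation theorem for eigendistributions on $\GL_5(\R)\times\R^5$.

We deduce that every twisted adjoint $L$-function of a cusp form on $\GL(5)$ over $\Q$ has at most finitely many poles. We also deduce the bound $23/50$ towards the Ramanujan--Petersson conjecture, for all such forms and all places, in place of the Luo--Rudnick--Sarnak bound $6/13$.
\end{abstract}

\maketitle

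\section{Introduction and main results}

Let $\Gamma$ be a congruence subgroup of $\GL_n(\Z)$. It is almost normal in $\GL_n(\Q)$. For pairs of this kind, R\u adulescu \cite{Ra} assembles the Hecke operators of all levels into one unitary representation of the Schlichting completion, and asks when it is weakly contained in the regular representation. On cusp forms this is the Ramanujan--Petersson problem.

Let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A_\Q)$. Each component $\Pi_v$ is induced from a representation $\bigotimes_j\tau_j|\det|^{\sigma_j}$, with $\tau_j$ tempered and $\sigma_j$ real. We put
$$m(\Pi,v)=\max_j|\sigma_j|.$$
The conjecture is that $m(\Pi,v)=0$. For $n=2,3,4$ one has the bounds $7/64$, $5/14$, $9/22$ of Kim and Sarnak (\cite[Appendix 2]{Ki}, \cite{BB}), and for $n=3$ there is a recent improvement by Gan \cite{Ga}. For $n\geq5$, the best bound valid for all $\Pi$ is that of Luo, Rudnick and Sarnak (\cite{LRS}, see also \cite{BB}):
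\begin{equation}\label{lrs}
m(\Pi,v)\leq \frac12-\frac1{n^2+1}.
\end{equation}

The number $n^2$ in (\ref{lrs}) is the degree of $L(s,(\Pi\otimes\chi)\times\widetilde\Pi)$. One expects this function to be divisible by $L(s,\chi)$, the quotient being the twisted adjoint $L$-function. Jacquet and Zagier \cite{JZ} discovered that this divisibility is tied to Dedekind's conjecture, which says that $\zeta_K/\zeta_F$ is entire, for the extensions $K/F$ of degree $n$. The relation was developed for $\GL(n)$ by Flicker \cite{Fl} and by L.~Yang \cite{Y1}, and Yang \cite{Y2} proved the holomorphy of adjoint $L$-functions for $n\leq4$.

Dedekind's conjecture holds for normal extensions, by Aramata and Brauer, and for extensions with solvable Galois closure (\cite{Uc}, \cite{vW}). The first open degree is therefore five. Calegari \cite{Ca} observed that quintic fields with exactly one real place can be treated with Hilbert modular forms of weight one. Our main result removes the condition on the signature. Throughout the paper, \emph{the strip} is the region $0<\Re s<1$.

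\begin{thm}\label{dedekind}
Let $F$ be a totally real number field, let $K/F$ be any extension of degree five, and let $\chi$ be a unitary Hecke character of $F$. Then
$$L(s,\chi\circ N_{K/F})/L(s,\chi)$$
is holomorphic in the strip. In particular $\zeta_K(s)/\zeta_F(s)$ is entire.
\end{thm}

Thus Artin's holomorphy conjecture holds for the four dimensional irreducible representations of every $A_5$-extension and every $S_5$-extension of a totally real field.

We write $\Lambda$ for completed $L$-functions. For a primitive Dirichlet character $\chi$ we put
$$\Lambda(s,\Ad\Pi\otimes\chi)=\Lambda(s,(\Pi\otimes\chi)\times\widetilde\Pi)/\Lambda(s,\chi).$$

\begin{thm}\label{adjoint}
Let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_5(\A_\Q)$.

{\rm (i)} Let $w$ be a prime at which $\Pi$ is unramified. There is a polynomial $R_w$, with $R_w(0)=1$, such that
$$R_w(\chi(w)w^{-s})\,\Lambda(s,\Ad\Pi\otimes\chi)$$
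is holomorphic in the strip for every $\chi$ unramified at $w$.

{\rm (ii)} For every $\chi$, the function $\Lambda(s,\Ad\Pi\otimes\chi)$ has at most finitely many poles.
\end{thm}

Since $R_w$ does not depend on $\chi$, part (i) suffices to lower the degree in (\ref{lrs}) from $25$ to $24$.

\begin{thm}\label{ramanujan}
For every unitary cuspidal automorphic representation $\Pi$ of $\GL_5(\A_\Q)$ and every place $v$,
$$m(\Pi,v)\leq \frac12-\frac1{25}=\frac{23}{50}.$$
\end{thm}

If $u$ is a Hecke--Maass cusp form for the modular group, then $\Sym^4u$ is a cusp form on $\GL(5)$ (\cite{Ki}, \cite{KS}). Theorem \ref{adjoint} gives in this case:

\begin{cor}
The product $\prod_{j=1}^4\Lambda(s,\Sym^{2j}u)$ has at most finitely many poles.
\end{cor}

\begin{rem}
We do not prove the Ramanujan--Petersson conjecture, and we do not improve the exponent $7/64$ for $\GL(2)$. We also do not exclude the finitely many poles in Theorem \ref{adjoint}.
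\end{rem}

\section{Outline of the paper}

Following \cite{JZ} and \cite{Fl}, we integrate an automorphic kernel on $\GL(5)$, along the diagonal, against an Eisenstein series. The result has two expansions (Section \ref{identity}). One is a sum of multiples of $L(s,\chi\circ N_{K/F})$ over quintic extensions $K$. The other is a sum over cusp forms.

Let $s_0$ be a zero of $L(s,\chi)$. Suppose first that the archimedean test functions are supported on matrices with exactly one real eigenvalue. Then only fields of the known signature occur, and the integral vanishes at $s_0$. This remains true after applying any Hecke operator. Hence the contribution of each cusp form vanishes separately.

Such a contribution is an eigendistribution in the archimedean test functions. In Section \ref{continuation} we prove that if it vanishes on matrices with one real eigenvalue, then it vanishes on all matrices with distinct eigenvalues. This is the new ingredient. It is modelled on Harish-Chandra's matching conditions for characters, which correspond to $s=1$. For characters the conclusion is false, but inside the strip it is true. We may then concentrate the test function at a generator of any quintic field (Section \ref{quintic}).

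In Section \ref{adjointsection} we use the same identity in the opposite direction. In Section \ref{bound} we apply the method of Duke and Iwaniec \cite{DI}, in the form described in \cite[\S1.2]{BB}.

\section{Unique continuation for equivariant eigendistributions}\label{continuation}

Let $H=\GL_5(\R)$, and let $V=\R^5$ be the space of row vectors. The group $H$ acts on $H\times V$ by $(g,v)h=(h^{-1}gh,vh)$. Let $H'$ be the set of elements with distinct complex eigenvalues, and let $\Omega\subseteq H'$ consist of those with exactly one real eigenvalue.

Let $\cP$ be the manifold of real monic quintics with nonzero constant term, and let $c(g)\in\cP$ be the characteristic polynomial of $g$. Let $M(g,v)$ be the matrix with rows $vg^{-2},vg^{-1},v,vg,vg^2$, and put
$$\delta(g,v)=\det M(g,v).$$
Then $\delta\neq0$ exactly when $v$ is cyclic for $g$. The map $(c,M)$ identifies $\{\delta\neq0\}$ with $\cP\times H$, where $H$ acts by right translation on the second factor.

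We fix $s$ in the strip and $\epsilon\in\{0,1\}$, and put
$$\omega(x)={\rm sgn}(x)^\epsilon|x|^{s-1},\qquad \alpha_0=\tfrac12-s .$$

\begin{defn}
Let $\cX$ be the union of $H'\times V$ and the set of pairs $(g,v)$ with the following properties: $g$ has one Jordan block of size two and three further simple eigenvalues, and $v$ has a nonzero component in each of the four generalized eigenspaces. This is an open invariant subset of $H\times V$.

A generalized function $J$ on an open invariant set is \emph{equivariant} if $J((g,v)h)=\omega(\det h)J(g,v)$. It is an \emph{eigendistribution} if the center $\mathcal Z$ of the enveloping algebra of $H$, acting in the variable $g$, acts on $J$ by scalars.
\end{defn}

\begin{thm}\label{uc}
An equivariant eigendistribution on $\cX$ that vanishes on $\Omega\times V$ is zero.
\end{thm}

\begin{lemma}\label{regular}
Let $U\subseteq\cP$ be an open set of polynomials with distinct roots. An equivariant generalized function on $c^{-1}(U)\times V$ that vanishes where $\delta\neq0$ is zero.
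\end{lemma}

\begin{proof}
It is enough to consider the restriction to a transversal $T'\times V$, where $T'$ is an open set of regular elements in a maximal torus $T$. Write $T=\prod k_i^\times$ and $V=\prod k_i$, with $k_i=\R$ or $\C$, and let $d_i=[k_i:\R]$. The restriction is homogeneous of degree $d_i(s-1)$ in $x_i\in k_i$, and is supported on $\prod x_i=0$. A nonzero homogeneous generalized function supported on $x_i=0$ has degree in $-d_i-\Z_{\geq0}$. As $\Re s>0$, the restriction vanishes, by induction on the number of zero coordinates.
\end{proof}

Let $J$ be an equivariant eigendistribution on $\cX$. Where $\delta\neq0$ we may write
\begin{equation}\label{theta}
J=\omega(\delta)\,\Theta(c(g)),
\end{equation}
with a generalized function $\Theta$ on $c(\cX)\subseteq\cP$. Through (\ref{theta}), $\mathcal Z$ acts on $\Theta$ by algebraic differential operators on $\cP$, depending polynomially on $s$. We use two known facts.

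\smallskip
(a) These are the Heckman--Opdam operators of type $\GL_5$ with multiplicity parameter $s$. This is the radial part computation of \cite{EFK}; by polynomiality it is enough to know it for positive integers $s$. In particular, if $e^{t_i}$ are the eigenvalues of $g$, the Casimir operator $C$, normalized by an additive constant, acts as
$$L=\sum_i\partial_{t_i}^2+s\sum_{i<j}\coth\frac{t_i-t_j}{2}\,(\partial_{t_i}-\partial_{t_j}).$$

(b) The Heckman--Opdam system defines a flat connection of finite rank on the complement of the complex discriminant, with regular singularities along the discriminant (\cite{HO}, \cite[Part I, Chapter 4]{HS}).

\smallskip
We call \emph{chambers} the connected components of the set of polynomials in $\cP$ with distinct roots. A chamber is determined by the numbers of positive and of negative roots. By (b), $\Theta$ is analytic on each chamber.

The remaining points of $c(\cX)$ form the \emph{walls}. Near a point of a wall, let $z_1,z_2$ be the two roots that collide. We use analytic coordinates $(\Delta,y)$ with $\Delta=(z_1-z_2)^2/4$. Substituting $u=(t_1-t_2)^2$ in (a) gives the singular part $8(u\partial_u^2+(s+\frac12)\partial_u)$. Hence
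\begin{equation}\label{fuchs}
L=m\,\partial_\Delta(\Delta\partial_\Delta-\alpha_0)+L',
\end{equation}
where $m$ is analytic and nowhere zero, and $L'$ is a polynomial in $\Delta\partial_\Delta$ and $\partial_y$ with analytic coefficients.

The indicial roots of (\ref{fuchs}) are $0$ and $\alpha_0$, and $|\Re\alpha_0|<\frac12$. By (b), on either side of the wall we therefore have
\begin{equation}\label{form}
\Theta=A+B|\Delta|^{\alpha_0}\quad(\alpha_0\neq0),\qquad \Theta=A\log|\Delta|+B\quad(\alpha_0=0),
\end{equation}
where $A,B$ extend analytically across the wall, and $A$ is itself a solution. The indicial equation also shows that a solution $A$, or a solution $B|\Delta|^{\alpha_0}$, is zero if its analytic factor vanishes on the wall.

\begin{proof}[Proof of Theorem \ref{uc}]
Let $CJ=\lambda J$. Fix a point $c_0$ of a wall and a small neighborhood $U$ of it. Assume that $\Theta$ vanishes on one side of the wall in $U$. We prove that $\Theta=0$ near $c_0$, and that $J=0$ near every point of $\cX$ above $c_0$. Let the other side be $\{\pm\Delta>0\}$. We write $x_\pm^\alpha$ for $|x|^\alpha$ times the indicator function of $\{\pm x>0\}$.

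\smallskip
{\it Step 1: the cyclic points.} Let $\Theta_0$ be the locally integrable function that equals (\ref{form}) on $\{\pm\Delta>0\}$ and is zero elsewhere. Then $\Theta-\Theta_0$ is supported on the wall. By (\ref{fuchs}),
$$(L-\lambda)\Theta_0=c_1\,mA\,\delta_0(\Delta),$$
where $\delta_0$ is the Dirac measure and $c_1$ is a nonzero constant. Indeed, $(\Delta\partial_\Delta-\alpha_0)\Theta_0$ has boundary value $-\alpha_0A$ if $\alpha_0\neq0$, and $A$ if $\alpha_0=0$. On the other hand,
$$\partial_\Delta(\Delta\partial_\Delta-\alpha_0)\delta_0^{(j)}=-(j+1+\alpha_0)\,\delta_0^{(j+1)},$$
and $L'$ does not raise the transversal order. So $L-\lambda$ raises by exactly one the transversal order of a nonzero generalized function supported on the wall. Since $(L-\lambda)\Theta=0$, it follows that $\Theta=\Theta_0$ and that $A$ vanishes on the wall. Thus $A=0$ and
$$\Theta=B\Delta_\pm^{\alpha_0}\quad\text{on }U.$$

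\smallskip
{\it Step 2: coordinates at a non-cyclic point.} Let $x_0=(g_0,v_0)\in\cX$ lie above $c_0$, with $\delta(x_0)=0$. Such points exist: they are those where the component of $v_0$ in the Jordan block is an eigenvector.

For $(g,v)$ near $x_0$, the $g$-invariant plane belonging to $z_1,z_2$ varies analytically. Choose an analytic basis of it whose first vector is the component of $v$. In this basis $g$ acts by a matrix
$$\begin{pmatrix}t+b&a_1\\ a_2&t-b\end{pmatrix},$$
and $a_1=b=0$, $a_2\neq0$ at $x_0$. Put $a=-a_1a_2$. Then $a,b$ are part of a system of coordinates at $x_0$, and
$$\Delta=b^2-a,\qquad \delta=a\cdot(\text{a nowhere zero analytic function}).$$
Let $Y=\{a=b=0\}$. The map $c$ sends $Y$ onto a neighborhood of $c_0$ in the wall.

Let $\sigma$ be the principal symbol of $C$, viewed as a symmetric bilinear form. The functions $\sigma(d\delta,d\delta)/\delta^2$ and $\sigma(d\delta,d\Delta)/\delta$ are invariant and analytic where $\delta\neq0$. They are therefore pulled back from $U$, and so are locally bounded. Hence $\sigma(da,da)=\sigma(da,d\Delta)=0$ on $\{a=0\}$. As $2b\,db=d\Delta+da$, formula (\ref{fuchs}) gives on this hypersurface
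$$4b^2\sigma(db,db)=\sigma(d\Delta,d\Delta)=mb^2+O(b^4).$$
So $\sigma(db,db)\neq0$ on $Y$. Consequently:
\begin{equation}\label{order}
\begin{array}{c}\text{$C-\lambda$ raises by exactly two the transversal order}\\ \text{of a nonzero generalized function supported on $Y$.}\end{array}
\end{equation}

\smallskip
{\it Step 3: a residue on $Y$.} For $\Re z\geq0$ put $\alpha=\alpha_0+z$ and
$$J_z=\omega(\delta)B\Delta_\pm^{\alpha}.$$
Since $0<\Re s<1$, the function $|a|^{s-1}|b^2-a|^{\alpha}$ is locally integrable on $\R^2$. So $J_z$ is integrable near $x_0$, continuous in $z$, and holomorphic for $\Re z>0$. By Step 1 and Lemma \ref{regular}, $J-J_0$ is supported on $Y$ near $x_0$.

Off the wall, $|\Delta|^{-\alpha}(L-\lambda)(B|\Delta|^\alpha)$ is a polynomial in $z$ that vanishes at $z=0$. By (\ref{fuchs}) it equals $z(\alpha mB/\Delta+B_z)$, where $B_z$ is analytic on $U$ and polynomial in $z$. Hence
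\begin{equation}\label{family}
(C-\lambda)J_z=z\,\omega(\delta)\big(\pm\alpha mB\Delta_\pm^{\alpha-1}+B_z\Delta_\pm^\alpha\big)
\end{equation}
where $\delta\Delta\neq0$. By Lemma \ref{regular}, (\ref{family}) holds where $\Delta\neq0$. For large $\Re z$ it holds on a whole neighborhood of $x_0$, as one sees by cutting off the region $|\Delta|<\eta$ and letting $\eta\to0$.

We now continue (\ref{family}) to $z=0$. Consider on $\R^2$ the family
$$T_z=\alpha\,\omega(a)(b^2-a)_\pm^{\alpha-1}.$$
Away from the origin it is holomorphic for $\Re z>-\frac12$. Indeed, there the curves $a=0$ and $a=b^2$ are disjoint, and $\alpha x_\pm^{\alpha-1}$ is holomorphic for $\Re\alpha>-1$. Moreover $T_z$ is homogeneous of degree $2z-3$ under $(a,b)\mapsto(r^2a,rb)$. Choose $\psi\in C_c^\infty(\R^2\setminus\{0\})$ with $\int_0^\infty\psi(r^2a,rb)\,dr/r=1$ for all $(a,b)\neq0$. For a test function $\phi$,
$$\langle T_z,\phi\rangle=\int_0^\infty r^{2z-1}\big\langle T_z,\ \psi(a,b)\phi(r^2a,rb)\big\rangle\,dr.$$
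This continues $T_z$ to $\Re z>0$. It also shows that $z\langle T_z,\phi\rangle\to\kappa_\pm\phi(0)$ as $z\to0$, where
$$\kappa_\pm=\tfrac12\langle T_0,\psi\rangle=\int_\R\omega(a)\,\alpha_0(1-a)_\pm^{\alpha_0-1}\,da .$$
The last integral converges at $0$ and at infinity, and is taken in the sense of distributions at $a=1$. It is a sum of beta integrals, and the reflection formula gives
$$\kappa_+=\frac{\Gamma(s)\Gamma(\frac32-s)}{\sqrt\pi}\big(1+(-1)^\epsilon\cos\pi s\big),\qquad
\kappa_-=\frac{\Gamma(s)\Gamma(\frac32-s)}{\sqrt\pi}\,\sin\pi s .$$
Both numbers are nonzero, because $s$ lies in the strip.

Letting $z\to0$ in (\ref{family}), we find that $(C-\lambda)J_0$ is $B$ times a nowhere zero smooth density on $Y$. It has transversal order zero, and it equals $(C-\lambda)(J_0-J)$. By (\ref{order}), $J=J_0$ near $x_0$, and $B$ vanishes on the wall near $c_0$. Hence $B=0$, which proves our assertion.

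\smallskip
{\it Step 4: conclusion.} Every chamber can be reached from a chamber with one real root by crossing at most two walls. By the assertion and by analyticity, $\Theta$ vanishes on all chambers. Lemma \ref{regular} gives $J=0$ on $H'\times V$. Applying the assertion at every point of every wall, we obtain $J=0$ on $\cX$.
\end{proof}

\section{The Jacquet--Zagier identity}\label{identity}

Let $F$ be totally real, with ring of adeles $\A$, and let $G=\GL_5$. Let $A\cong\R_{>0}$ be embedded diagonally in the center of $G(F_\infty)$, and put $[G]=AG(F)\backslash G(\A)$. After a vertical shift of $s$, we may assume that $\chi$ is trivial on $\R_{>0}$. The groups $G(\cO_v)$ have volume one.

For a Schwartz function $\Phi$ on $\A^5$, let
$$E(g,s)=\int_A\sum_{\xi\in F^5\setminus\{0\}}\Phi(\xi zg)\,\chi(\det g)|\det zg|^s\,dz,\qquad \Re s>1 .$$
It continues holomorphically to the strip. There it has moderate growth on $[G]$, locally uniformly in $s$, and it depends continuously on $\Phi$ \cite[I, \S4]{JS}. For a Schwartz function $f$ on $G(\A)$ put
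$$f^A(x)=\int_Af(zx)\,dz,\qquad K_f(x,y)=\sum_{\gamma\in G(F)}f^A(x^{-1}\gamma y).$$
Then $K_f$ is the kernel of the convolution operator $R(f)$ on $L^2([G])$. We define
$$I(f,s)=\int_{[G]}K_f(g,g)E(g,s)\,dg .$$

We say that $f$ is \emph{elliptic} if, for some finite place $w$, the characteristic polynomial of $x_w$ is irreducible over $F_w$ for all $x$ in the support of $f$. The following is the elliptic part of the formula of \cite{JZ} and \cite{Fl}.

\begin{prop}\label{geometric}
Let $f$ be elliptic. Then
$$I(f,s)=\sum_PI_P(f,s),$$
where $P$ runs over the monic irreducible quintics over $F$. The sum converges locally uniformly in the strip. If $K=F[x]/(P)$, then $I_P(f,s)/L(s,\chi\circ N_{K/F})$ is holomorphic in the strip.

If $f$ has compact support, then $I_P(f,s)$ is the continuation from $\Re s>1$ of
\begin{equation}\label{orbital}
\int_{G(\A)}f^A(g^{-1}\gamma g)\,\Phi(eg)\,\chi(\det g)|\det g|^s\,dg .
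\end{equation}
Here $\gamma\in G(F)$ has characteristic polynomial $P$, and $e\in F^5\setminus\{0\}$.
\end{prop}

\begin{proof}
Only those $\gamma$ with irreducible characteristic polynomial contribute to $K_f(g,g)$. They lie in no proper parabolic subgroup. For $g$ in a Siegel set, their entries lie in a fixed fractional ideal and $|N_{F/\Q}\det\gamma|$ takes finitely many values. So the norm of $g^{-1}\gamma g$ is bounded below by a positive power of the height of $g$. It follows that $\sum_\gamma|f^A(g^{-1}\gamma g)|$ is rapidly decreasing, and we may group the terms by conjugacy classes.

The centralizer of $\gamma$ is the torus $T$ with $T(F)=K^\times$. The class of $\gamma$ contributes
$$I_P(f,s)=\int_{T(\A)\backslash G(\A)}f^A(g^{-1}\gamma g)\int_{AT(F)\backslash T(\A)}E(tg,s)\,dt\,dg .$$
The group $K^\times$ acts simply transitively on $F^5\setminus\{0\}$. Hence the inner integral is $\chi(\det g)|\det g|^s$ times the Tate integral of $t\mapsto\Phi(etg)$ against $\chi\circ N_{K/F}$. This gives both assertions.
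\end{proof}

For a cuspidal representation $\Pi\subseteq L^2([G])$, let $K_{f,\Pi}$ be the kernel of the restriction of $R(f)$ to $\Pi$, and put
$$I_\Pi(f,s)=\int_{[G]}K_{f,\Pi}(g,g)E(g,s)\,dg .$$
The sum $\sum_\Pi|K_{f,\Pi}(g,g)|$ is rapidly decreasing. So, if $R(f)$ has cuspidal image, then
\begin{equation}\label{spectral}
I(f,s)=\sum_\Pi I_\Pi(f,s),
\end{equation}
with absolute and locally uniform convergence in the strip.

\section{Dedekind's conjecture for quintic fields}\label{quintic}

We first record the known signature. The argument is Calegari's \cite{Ca}, combined with the later theorem of Pilloni and Stroh \cite{PS}: every irreducible, totally odd, two dimensional Artin representation over a totally real field is automorphic. Over $\Q$ that theorem is due to Khare and Wintenberger.

\begin{lemma}\label{seed}
Theorem \ref{dedekind} holds if $K$ has exactly one real place above each real place of $F$.
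\end{lemma}

\begin{proof}
Write ${\rm Ind}_K^F1=1\oplus r_K$. The quotient in question is $L(s,r_K\otimes\chi)$. Its Euler factors have no zeros or poles in the strip, so we may omit finitely many of them. If the Galois group of the normal closure is solvable, then $r_K$ is a sum of representations induced from characters, and we are done.

Otherwise the group is $A_5$ or $S_5$. Let $F'$ be the fixed field of $A_5$. Every complex conjugation is a product of two transpositions, so $F'$ is totally real. By Tate's theorem, the two embeddings of $A_5$ in $\PGL_2(\C)$ lift to Artin representations $\rho,\rho'$ over $F'$. They are totally odd, since complex conjugations map to non-scalar involutions. Hence they are automorphic.

Let $r=\rho\otimes\rho'$ if $F'=F$, and let $r$ be the Asai representation of $\rho$ otherwise. Then $r$ is automorphic on $\GL_4$ over $F$ (\cite{R1}, \cite{R2}, \cite{Kr}). Over $F'$ the projective representations defined by $r$ and $r_K$ agree. Their common image $A_5$ has trivial centralizer in $\PGL_4(\C)$, so they agree over $F$. Thus $r_K$ is a twist of $r$ by a character, and the lemma follows.
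\end{proof}

\begin{proof}[Proof of Theorem \ref{dedekind}]
Let $s_0$ be a zero of $L(s,\chi)$ in the strip, of order $k$. Let $\gamma$ be an algebraic integer generating $K$ over $F$, with minimal polynomial $P$. We identify $K$ with $F^5$ through the basis $1,\gamma,\dots,\gamma^4$, and let $e$ correspond to $1$. Let $S$ consist of the real places and the primes dividing $P(0)$, the discriminant of $P$, or the conductor of $\chi$.

\smallskip
{\it Step 1: the finite places.} The Galois group of $P$ contains a $5$-cycle. So there are two primes $w_1,w_2\notin S$ modulo which $P$ is irreducible. For $v\notin S$, let $\Phi_v$ be the indicator function of $\cO_v^5$. Let $f_v$ be the following class function on $G(\cO_v)$, extended by zero.

\begin{itemize}
\item For $v\neq w_1,w_2$, it is the constant $1$.
\item For $v=w_1$, it is the indicator function of the elements whose characteristic polynomial is irreducible modulo $w_1$.
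\item For $v=w_2$, it is the inflation of a cuspidal character of $\GL_5(\mathbb F_q)$ that does not vanish at $\gamma$, where $q=Nw_2$.
\end{itemize}

Such a character exists. The values of the cuspidal characters at $\gamma$ are the sums $\sum_{i=0}^4\theta(\gamma^{q^i})$, where $\theta$ is a character of $\mathbb F_{q^5}^\times$ not factoring through the norm. The squares of the moduli of these sums, over all $\theta$, add up to $5(q^5-1)$, and the excluded $\theta$ contribute only $25(q-1)$.

For $v\notin S$ the order $\cO_v[\gamma]$ is maximal, so its stable lattices are its fractional ideals. Hence the local factor of (\ref{orbital}) is
$$f_v(\gamma)L_v(s,\chi\circ N_{K/F}),\qquad f_v(\gamma)\neq0.$$

For finite $v\in S$, let $f_v$ and $\Phi_v$ be the indicator functions of small neighborhoods of $\gamma$ and $e$. As $e$ is cyclic for $\gamma$, the local integrand is supported near $g=1$. So the local factor is a positive constant.

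For every $f_\infty$, the function $f=f_\infty\otimes\bigotimes_v f_v$ is elliptic, because of $w_1$. The operator $R(f)$ has cuspidal image, because $f_{w_2}$ is a supercusp form.

\smallskip
{\it Step 2: the Hecke operators.} Suppose that $f_v\in C_c^\infty(\Omega)$ at every real place $v$. Let $\mathcal T$ be a spherical Hecke operator supported outside $S\cup\{w_1,w_2\}$. Only fields as in Lemma \ref{seed} occur in the expansion of $I(f*\mathcal T,s)$ given by Proposition \ref{geometric}. By (\ref{spectral}),
$$\sum_\Pi\lambda_\Pi(\mathcal T)\,\partial_s^jI_\Pi(f,s_0)=0,\qquad 0\leq j<k,$$
where $\lambda_\Pi(\mathcal T)$ is the Hecke eigenvalue.

The coefficients $\partial_s^jI_\Pi(f,s_0)$ are absolutely summable. The systems $\lambda_\Pi$ are distinct, by strong multiplicity one \cite{JS}. They lie in a compact set, on which the Hecke algebra is self-adjoint and separates points. By the Stone--Weierstrass theorem, each $I_\Pi(f,s)$ vanishes at $s_0$ to order at least $k$.

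\smallskip
{\it Step 3: unique continuation.} Fix $\Pi$ and a real place $v$, and fix the data at the other real places. As a function of $f_v\otimes\Phi_v$, the integral $I_\Pi(f,s)$ is a family $J^{(s)}$ of eigendistributions on $H\times V$, holomorphic in $s$. The change of variable $g\mapsto gh$ shows that $J^{(s)}$ is equivariant for the character $\chi_v|\cdot|^{s-1}$. This character has the form considered in Section \ref{continuation}.

Suppose that the restriction of $J^{(s)}$ to $\cX$ vanishes at $s_0$ to order exactly $j<k$. Its leading Taylor coefficient is then a nonzero equivariant eigendistribution on $\cX$. By Step 2 it vanishes on $\Omega\times V$, which contradicts Theorem \ref{uc}.

So the conclusion of Step 2 holds for all $f_v\in C_c^\infty(H')$. We repeat this at the other real places, one at a time, and sum over $\Pi$. We obtain that $I(f,s)$ vanishes at $s_0$ to order at least $k$ whenever all the archimedean $f_v$ lie in $C_c^\infty(H')$.

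\smallskip
{\it Step 4: isolating $K$.} At the real places, let $f_v$ and $\Phi_v$ be nonnegative bump functions concentrated at $\gamma$ and $e$. Consider a polynomial that contributes to $I(f,s)$. It has coefficients in $\cO_F$, and its constant term generates the ideal $(P(0))$. The last condition forces the variable $z\in A$ to be close to $1$. So the polynomial is close to $P$ at all real places, and hence equals $P$.

The archimedean integrand in (\ref{orbital}) is supported near $g=1$, so the archimedean factor is nonzero at $s_0$. Therefore $I(f,s)$ is the product of $L^S(s,\chi\circ N_{K/F})$ and an entire function that does not vanish at $s_0$. It follows that $L(s,\chi\circ N_{K/F})$ vanishes at $s_0$ to order at least $k$.

This proves holomorphy in the strip. The function $\zeta_K/\zeta_F$ is holomorphic for $\Re s\geq1$, and by the functional equation also for $\Re s\leq0$.
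\end{proof}

\section{The adjoint $L$-function}\label{adjointsection}

From now on $F=\Q$. For Whittaker functions $W,W'$ of $\Pi_v$ we consider the Rankin--Selberg integrals
$$Z_v(s,W,W',\Phi_v)=\int_{N(\Q_v)\backslash G(\Q_v)}W(g)\overline{W'(g)}\,\Phi_v(e_5g)\,\chi_v(\det g)|\det g|_v^s\,dg .$$
Their quotients by $L(s,(\Pi_v\otimes\chi_v)\times\widetilde\Pi_v)$ are entire and have no common zero. This remains true for vectors that are finite under the maximal compact subgroup. At a prime $p$ the quotients are Laurent polynomials in $p^{-s}$ (\cite{JPSS}, \cite{Ja}).

The character of an unramified principal series vanishes on elliptic elements. The next lemma shows that its Rankin--Selberg deformation does not.

\begin{lemma}\label{local}
Let $\Pi$ and $\chi$ be unramified at $w$. Let $f_w$ be the indicator function of the elements of $G(\Z_w)$ with irreducible characteristic polynomial modulo $w$. Let $\Phi_w$ be the indicator function of the primitive vectors. Put $X=\chi(w)w^{-s}$, and let $W$ run over an orthonormal basis of $\Pi_w$. Then
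$$\sum_WZ_w(s,\Pi_w(f_w)W,W,\Phi_w)=c\,X^{-10}R_w(X)\,L(s,(\Pi_w\otimes\chi_w)\times\widetilde\Pi_w),$$
where $c\neq0$, and $R_w$ is a polynomial independent of $\chi$ with $R_w(0)=1$.
\end{lemma}

\begin{proof}
The representation $\Pi_w$ is a full unramified principal series. Only the vectors fixed by the first congruence subgroup contribute. They form the representation ${\rm Ind}_B^G1$ of $G(\mathbb F_w)$. On each irreducible constituent, $f_w$ acts by a scalar. This scalar is nonzero on the Steinberg representation, whose character equals $1$ on the support of $f_w$.

Choose a basis adapted to this decomposition, and let $c_W$ be the scalars. By the Iwasawa decomposition, the sum equals
$$\sum_Wc_W\sum_{\nu\in\Z^5,\ \nu_5=0}X^{\nu_1+\dots+\nu_4}\,\delta_B(w^\nu)^{-1}\int_{G(\Z_w)}|W(w^\nu k)|^2dk ,$$
where $\delta_B$ is the modular character. We have $W(w^\nu k)=0$ unless $\nu_i-\nu_{i+1}\geq-1$ for all $i$. So the lowest possible power is $X^{-10}$, and it comes only from $\nu=(-4,-3,-2,-1,0)$.

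For this $\nu$, the function $k\mapsto W(w^\nu k)$ lies in the Gelfand--Graev representation of $G(\mathbb F_w)$. It therefore vanishes unless $W$ is in the Steinberg constituent.

It does not vanish for all $W$. Indeed, $W\mapsto W(w^\nu)$ is a nonzero multiple of the Jacquet integral for a character $\psi'$ of $N(\Q_w)$ that induces a generic character of $N(\mathbb F_w)$. Let $w_0$ be the long Weyl element. The vector supported on $Bw_0N(\Z_w)$, with value $\psi'(n)$ at $w_0n$, is fixed by the first congruence subgroup and has nonzero Jacquet integral.

So the coefficient of $X^{-10}$ is nonzero, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adjoint}]
After a twist we may assume that $\Pi\subseteq L^2([G])$. Fix $s_0$ in the strip. Let $S$ consist of $\infty$, $w$, and the primes where $\Pi$ or $\chi$ ramifies.

Outside $S$ we take the standard unramified data, and at $w$ the data of Lemma \ref{local}. At each other $v\in S$, choose $W,W',\Phi_v$ such that the quotient of $Z_v$ by the local $L$-factor is nonzero at $s_0$. Choose $f_v$ such that $\Pi_v(f_v)$ is the rank one operator $\langle\,\cdot\,,W'\rangle W$. We may assume that $f$ transforms under the central subgroup $\widehat\Z^\times$ by the inverse of the central character of $\Pi$. By Rankin--Selberg unfolding,
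\begin{equation}\label{rs}
I_\Pi(f,s)=h(s)\,R_w(\chi(w)w^{-s})\,\Lambda(s,(\Pi\otimes\chi)\times\widetilde\Pi),
\end{equation}
where $h$ is entire and $h(s_0)\neq0$.

We now use the theorem of Beuzart-Plessis, Liu, Zhang and Zhu \cite[Theorem 1.1 and \S3]{BLZZ}, which applies to every cuspidal representation of $\GL(n)$ by \cite{JS}. It gives a multiplier $\mu$ of the Schwartz algebra, acting only at $\infty$ and at primes outside $S$, with the following properties: $R(\mu\star f)$ has image in $\Pi$, and $\Pi(\mu\star f)=\Pi(f)$. Hence
$$I(\mu\star f,s)=I_\Pi(f,s).$$

The function $\mu\star f$ is still elliptic, because its component at $w$ is unchanged. By Proposition \ref{geometric} and Theorem \ref{dedekind}, the quotient $I(\mu\star f,s)/L(s,\chi)$ is holomorphic in the strip. Together with (\ref{rs}), this proves (i) at $s_0$.

For (ii), choose two different primes $w,w'$ at which $\Pi$ and $\chi$ are unramified. At a pole $s$ in the strip, the pair $(w^{-s},w'^{-s})$ lies in a fixed finite set, by (i). This pair determines $s$. For $\Re s\geq1$ the only possible pole is $s=1$, and the functional equation covers $\Re s\leq0$.
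\end{proof}

\section{The bound for the Hecke eigenvalues}\label{bound}

\begin{proof}[Proof of Theorem \ref{ramanujan}]
Put $\beta=2m(\Pi,v)$. We may assume that $\beta>0$, and $\beta<1$ by (\ref{lrs}). The local factor $L(s,\Pi_v\times\widetilde\Pi_v)$ has a pole at $s=\beta$. Hence so has its quotient $L(s,\Ad\Pi_v)$ by the local zeta factor.

Fix a prime $w\neq v$ at which $\Pi$ is unramified, and let $N$ be the conductor of $\Pi\times\widetilde\Pi$. Define $b(m)$ by
$$R_w(w^{-s})L(s,\Ad\Pi)=\sum_mb(m)m^{-s}.$$
This series converges absolutely for $\Re s>1$ \cite{JS}.

Let $q\nmid wN$ be a prime at which $\Pi$ is unramified, and let $\chi$ be a nontrivial even character modulo $q$. Then
$$D(s,\chi):=\sum_mb(m)\chi(m)m^{-s}=R_w(\chi(w)w^{-s})L(s,\Ad\Pi\otimes\chi).$$
Dividing the Rankin--Selberg functional equation (see \cite{LRS}) by that of $L(s,\chi)$, we get
\begin{equation}\label{fe}
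L(s,\Ad\Pi\otimes\chi)=\chi(N)\Big(\frac{\tau(\chi)}{\sqrt q}\Big)^{24}q^{12-24s}\,\gamma(s)\,L(1-s,\Ad\Pi\otimes\overline\chi).
\end{equation}
Here $\tau(\chi)$ is the Gauss sum. The function $\gamma(s)$ does not depend on $q$ or $\chi$. It is holomorphic for $\Re s\leq0$, with polynomial growth on vertical lines.

By Theorem \ref{adjoint} and (\ref{fe}), $D(s,\chi)$ is entire. It is a quotient of entire functions of finite order, so by the Phragm\'en--Lindel\"of principle it has polynomial growth in vertical strips. If $v=\infty$, then Theorem \ref{adjoint} also gives $D(\beta,\chi)=0$.

Let $X$ be large. We choose an integer $n$ and a smooth function $W$ on $(0,\infty)$ as follows.

\begin{itemize}
\item If $v=p$ is finite, then $n=X=p^k$, and $W$ is supported in $[\frac12,2]$ with $W(1)=1$.
\item If $v=\infty$, then $n=1$, $W(y)=y^{-\beta}$ for $y\leq1$, and $W(y)=0$ for $y\geq2$.
\end{itemize}

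In both cases the Mellin transform $\widehat W$ decays rapidly on vertical lines, and $\widehat W(s)D(s,\chi)$ is entire. Let $Q=X^{2/25}$, and let $\cQ$ be the set of primes in $[Q,2Q]$. We estimate in two ways
$$\Sigma=\sum_{q\in\cQ}\frac2{q-1}\sum_{\substack{\chi\bmod q\\ \chi\neq1,\ \chi(-1)=1}}\overline\chi(n)\sum_mb(m)\chi(m)W(m/X).$$

By orthogonality, the coefficient of $b(m)W(m/X)$ is
$$\#\{q\in\cQ:\ m\equiv\pm n\bmod q\}+O(1).$$
For $m\neq n$ this is $O(1)$, since $0<|m^2-n^2|\leq4Q^{25}$. Hence
$$\Sigma=|\cQ|\,b(n)W(n/X)+O(X^{1+\varepsilon}).$$

On the other hand, we write the inner sum as a Mellin integral, move the contour to $\Re s=-\varepsilon$, and apply (\ref{fe}). The dual series converges absolutely there. Deligne's bound for hyper-Kloosterman sums \cite{De} gives, uniformly in $y$,
$$\frac2{q-1}\sum_{\chi\neq1,\ \chi(-1)=1}\Big(\frac{\tau(\chi)}{\sqrt q}\Big)^{24}\chi(y)\ll q^{-1/2}.$$
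Therefore $\Sigma\ll|\cQ|\,Q^{23/2+24\varepsilon}$. Comparing the two estimates, we obtain for every $\varepsilon>0$
$$b(n)W(n/X)\ll X^\varepsilon\big(X/Q+Q^{23/2}\big)\ll X^{23/25+\varepsilon}.$$

If $v=\infty$, the left hand side is $X^\beta$. If $v=p$, the estimate shows that $\sum_kb(p^k)p^{-ks}=L(s,\Ad\Pi_p)$ has no pole with $\Re s>23/25$. In both cases $\beta\leq23/25$.
\end{proof}

\end{document}
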